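\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newcommand\proof{\noindent{\bf Proof.\ }}
\newcommand\qed{\hspace*{\fill}Q.E.D.\vskip12pt}
\newcommand\sO{{\cal O}}
\newcommand\sI{{\cal I}}
\newcommand\sE{{\cal E}}
\newcommand\sH{{\cal H}}
\newcommand\sL{{\cal L}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\db{\bar\partial}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\irr{irr}
\DeclareMathOperator\cg{cov.gon}
\DeclareMathOperator\Log{Log}
\numberwithin{equation}{section}

\begin{document}
\title{Property (T), canonical systems and the irrationality of \'etale covers of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

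\section*{Introduction}

Let $X$ be a complex projective manifold, and let $Y\to X$ run through its connected finite \'etale covers, of degree $d$. If $X$ is a curve, the gonality of $Y$ is at most a constant times $d$. By Li and Yau [LY82] it is also at least a constant times $d$, provided the first eigenvalue $\lambda_1(Y)$ of the Laplacian stays away from zero. This underlies the bounds of Zograf and Abramovich for modular curves [Zo87], [Ab96], and the arithmetic applications in [EHK12].

In higher dimension the gonality is replaced by two invariants, see [BDELU17]. The {\it degree of irrationality} $\irr(Y)$ is the least degree of a dominant rational map $Y\dashrightarrow\bP^{\dim Y}$. The {\it covering gonality} $\cg(Y)$ is the least gonality of the general member of a covering family of curves. One has
$$\cg(Y)\le\irr(Y)\le d\cdot\irr(X),$$
and the problem is to decide whether an expansion property of $\pi_1(X)$ again forces linear growth. A spectral gap does not suffice: take a product of two curves and cover only one factor. The earlier results on linear systems and curves in covers which we know of go through injectivity radii or Seshadri constants, and assume a curvature condition or a large fundamental group ([Ye00], [HT06], [DD19]). They do not give linear growth. We solve the problem for surfaces whose fundamental group is a Kazhdan group, with no further hypothesis.

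\begin{theorem}\label{A}
Let $X$ be a smooth projective surface such that $\pi_1(X)$ has property {\rm (T)}. There is $c>0$ such that every connected \'etale cover $Y\to X$ of degree $d$ satisfies
$$c\,d\le\cg(Y)\le\irr(Y)\le\irr(X)\,d.$$
\end{theorem}

\noindent Examples are the smooth complete intersection surfaces in compact quotients of irreducible bounded symmetric domains of rank at least two. The same statement is false in dimension three, as $X\times\bP^1$ shows. Our method says nothing about quotients of the ball or the bidisc, whose groups do not have (T).

Theorem \ref{A} is a consequence of a more precise result on the canonical system. Fix an ample divisor $H$ on $X$. Let $H_Y$ be its pull-back, and put $\deg D=D\cdot H_Y$.

\begin{theorem}\label{B}
For $X$ as above there are $c,C>0$ with the following property. Let $Y\to X$ be a connected \'etale cover of degree $d$, and let $S\subset Y$ be a finite subscheme of length $\ell\le cd$. If
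$$H^0(Y,K_Y)\to H^0(S,K_Y|_S)$$
is not surjective, then $S$ meets an irreducible curve $\Gamma$ with $\deg\Gamma\le C\ell$ and $\Gamma^2<0$.
\end{theorem}

\noindent This resembles the theorems of Reider [Re88] and Beltrametti--Sommese [BS91] on $K_Y+L$, where $L$ is nef and $L^2>4\ell$. Here $L=0$, and property (T) takes the place of the positivity of $L$. The last assertion of the theorem comes from a strengthening of the Hodge index theorem for effective divisors of small degree:

\begin{theorem}\label{C}
For $X$ as above there is $c>0$ such that every effective divisor $D$ with $\deg D\le cd$, on a connected \'etale cover of degree $d$, satisfies $D^2\le-c\deg D$.
\end{theorem}

\noindent It implies a weak Lefschetz theorem in the sense of Nori [No83] for curves whose normal degree is zero or slightly negative (Corollary \ref{nori}).

Both theorems rest on one inequality, Theorem \ref{curv}. Roughly, if a holomorphic section of a hermitian bundle on $Y$ is an eigenvector of the mean curvature with eigenvalue $\alpha$, then $\alpha$ is bounded by a constant times the mean {\it square} of the curvature. For Theorem \ref{C} we apply this to $\sO_Y(D)$. For Theorem \ref{B} we apply it to the rank two bundle attached to $S$. That bundle is not stable, so a suitable metric has to be constructed.

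The rescaling argument in Section 1 goes back to Mok, Korevaar--Schoen and Shalom ([Mo95], [KS97], [Sh00]). Section 3 uses the methods of Donaldson, Uhlenbeck--Yau and Simpson ([Do85], [UY86], [Si88]), and a variant of Hersch's balancing trick, on which [LY82] is also based. Related equations for extensions appear in [BG95], and a related functional on curves in [GU07].

\tableofcontents

\section{Almost harmonic sections}

We use three standard consequences of property (T) for $\pi_1(X)$.
\begin{enumerate}
\item Every affine isometric action of $\pi_1(X)$ on a real Hilbert space has a fixed point [BHV08, Theorem 2.12.4].
\item Every finite cover $Y$ has $b_1(Y)=0$ [BHV08, Chapter 1].
\item For a fixed metric on $X$ there is $\lambda>0$ with $\lambda_1(Y)\ge\lambda$ for all connected finite covers $Y$ [Br86].
\end{enumerate}

\begin{notation}{\rm
Covers carry the pulled-back metric, and $\Delta=-d^*d$. The letter $C$ denotes constants which depend only on $X$ and its metric, and which may change from line to line.}
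\end{notation}

\begin{proposition}\label{harm}
Let $X$ be a compact Riemannian manifold such that $\pi_1(X)$ has {\rm (T)}. Let $Y\to X$ be a finite cover, and let $E$ be a hermitian bundle of rank $k\le2$ on $Y$, with a unitary connection $\nabla$ of curvature $F$. Let $v$ be a smooth section with $|v|\le1$ and $\nabla^*\nabla v=f_1+f_2$. Then
$$\|\nabla v\|_2^2\le C\big(\|F\|_2^2+\|f_1\|_1+\|f_2\|_2^2\big).$$
\end{proposition}

\proof Fix $r>0$ such that $10r$ is less than the convexity radius of $X$. Choose finitely many $x_i\in X$ such that the balls $B(x_i,r/2)$ cover $X$. For a point $a\in Y$ over some $x_i$, write $B_a^t=B(a,tr)$ and
$$\epsilon_a^2=\int_{B_a^{10}}\big(|F|^2+|f_1|+|f_2|^2\big),\qquad\epsilon^2=\sum_a\epsilon_a^2 .$$
These balls have bounded overlap, so it suffices to show $\|\nabla v\|_2\le C\epsilon$.

\medskip\noindent{\it (1) Local frames.} Use normal coordinates on $B_a^{10}$. Take a unitary frame which is parallel along the segments issuing from a point $z$. Its connection form satisfies
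$$|A(x)|\le C\int_0^1|F|((1-t)z+tx)\,dt.$$
Square this and integrate in both $x$ and $z$. Since one of $t,1-t$ is at least $1/2$, some $z$ gives a frame with $\|A_a\|_{L^2(B_a^{10})}\le C\epsilon_a$. Let $v_a:B_a^{10}\to\bC^k$ represent $v$ in this frame.

Let $w\in\bC^k$ with $|w|\le1$. Testing the equation against $v_a-w$ times the square of a cut-off function gives, for $(t,t')=(9,10)$ or $(1/2,1)$,
\begin{equation}\label{cacc}
\int_{B_a^t}|\nabla v|^2\le C\int_{B_a^{t'}}|v_a-w|^2+C\epsilon_a^2.
\end{equation}
Suppose $\epsilon_a\le1$. Then $\|\nabla v\|_{L^2(B_a^9)}\le C$. In the identity
$$d^*dv_a=(f_1+f_2-A_a^*\nabla v)-d^*(A_av_a)$$
both bracketed terms therefore have norm at most $C\epsilon_a$ in $L^1(B_a^9)$. Subtracting their Green potentials, we obtain a harmonic function $h_a:B_a^9\to\bC^k$ with
\begin{equation}\label{approx}
\|v_a-h_a\|_{L^1(B_a^9)}\le C\epsilon_a,\qquad |h_a|\le C\ \hbox{ on }B_a^8.
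\end{equation}
If $\epsilon_a>1$ we put $h_a=0$, and (\ref{approx}) still holds.

Suppose that $B_a^1$ meets $B_b^1$. The change of frame $v_a=g_{ab}v_b$ satisfies $dg_{ab}=g_{ab}A_b-A_ag_{ab}$. By the Poincar\'e inequality, $g_{ab}$ is within $C(\epsilon_a+\epsilon_b)$ of a constant unitary matrix $c_{ab}$ in $L^2(B_a^5)$. We take $c_{aa}=1$. Interior estimates for harmonic functions give
$$|h_a-c_{ab}h_b|\le C(\epsilon_a+\epsilon_b)\quad\hbox{on }B_a^4.$$
If $B_a^1,B_b^1,B_{b'}^1$ have a common point, the cocycle relation for the $g_{ab}$ gives
$$|c_{ab}c_{bb'}-c_{ab'}|\le C(\epsilon_a+\epsilon_b+\epsilon_{b'}).$$

\medskip\noindent{\it (2) Use of property {\rm (T)}.} Let $\sH_i$ be the orthogonal sum of copies of $\bC^k$ indexed by the points $a$ over $x_i$. Let $\|w\|_\infty$ be the largest norm of a component of $w\in\sH_i$. The $h_a$ form a harmonic map $H_i:B(x_i,8r)\to\sH_i$ with $\|H_i\|_\infty\le C$.

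The nerve of the cover of $X$ by the convex balls $B_i=B(x_i,r)$ has fundamental group $\pi_1(X)$. For an edge $ij$ of the nerve, the $c_{ab}$ form a unitary map $U_{ij}:\sH_j\to\sH_i$ which preserves $\|\cdot\|_\infty$. By step (1), for edges $ij$ and triangles $ijj'$,
\begin{equation}\label{cocycle}
\|H_i-U_{ij}H_j\|\le C\epsilon\ \hbox{ on }B(x_i,4r),\qquad
\|(U_{ij}U_{jj'}-U_{ij'})w\|\le C\epsilon\|w\|_\infty .
\end{equation}
We claim that $N:=\max_i{\rm diam}\,H_i(B_i)$ is at most $C\epsilon$.

Otherwise there is a sequence of data $(Y,E,\nabla,v)$ with $\epsilon/N\to0$. An edge path $p=(1,i_1,\dots,i_m)$ determines a lift of $B_{i_m}$ to the universal cover $\tilde X$. On this lift define
$$\varphi_p=\big(U_{1i_1}\cdots U_{i_{m-1}i_m}H_{i_m}-H_1(x_1)\big)/N.$$
For fixed $p$ these harmonic maps to $\sH_1$ are bounded along the sequence. So are their derivatives on compact subsets. Homotopic paths differ by finitely many moves across triangles, possibly degenerate ones. Hence, by (\ref{cocycle}), $\varphi_p-\varphi_{p'}\to0$ wherever both are defined. Passing to an ultralimit, we obtain a harmonic map $\varphi$ from $\tilde X$ to a Hilbert space.

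This map is not constant. Indeed, $B_i$ is connected and is covered by balls $B(x_j,r/2)$ with $j$ equal or adjacent to $i$. So (\ref{cocycle}) shows that some $H_j(B(x_j,r/2))$ has diameter at least $N/C$.

Prefixing a loop to $p$ changes $\varphi_p$ by an isometry which does not depend on $p$. Therefore $\|\varphi(\gamma x)-\varphi(\gamma y)\|=\|\varphi(x)-\varphi(y)\|$ for $\gamma\in\pi_1(X)$. Thus $\varphi$ is equivariant for an affine isometric action on the closed real affine hull of its image. This action has a fixed point $o$. The function $\|\varphi-o\|^2$ descends to $X$, and its Laplacian is $2|d\varphi|^2$. So $\varphi$ is constant. This contradiction proves the claim.

\medskip\noindent{\it (3) Conclusion.} Let $w_a$ be the mean of $v_a$ on $B_a^1$. The claim and (\ref{approx}) give $\sum_a\|v_a-w_a\|^2_{L^1(B_a^1)}\le C\epsilon^2$. For every $\delta>0$ we have on $B_a^1$
$$\|v_a-w_a\|_2^2\le\delta\|dv_a\|_2^2+C_\delta\|v_a-w_a\|_1^2,\qquad
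\|dv_a\|_2\le\|\nabla v\|_2+C\epsilon_a.$$
Insert this in (\ref{cacc}) with $(t,t')=(1/2,1)$ and sum over $a$. For small $\delta$ the gradient term is absorbed on the left.
\qed

\section{A curvature inequality and small divisors}

From now on $X$ is a smooth projective surface such that $\pi_1(X)$ has (T), and $\omega$ is a K\"ahler form in $c_1(H)$. The connected cover $Y$ has degree $d$ and volume $V=dH^2/2$.

Let $E$ be a hermitian holomorphic bundle on $Y$, with Chern connection $\nabla$, curvature $F$ and mean curvature $M=i\Lambda F$. Let $s\ne0$ be a holomorphic section. Outside its zero set put
$$u=\log|s|,\qquad\rho=\frac{|\nabla s|^2}{|s|^2},\qquad
\mu=\frac{|(\nabla s)^\perp|^2}{|s|^2},\qquad m=\frac{\langle Ms,s\rangle}{|s|^2},$$
where $\perp$ denotes the component orthogonal to $s$. The Bochner formula $\nabla^*\nabla s=Ms$ and the decomposition $\nabla s=2\partial u\cdot s+(\nabla s)^\perp$ give
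\begin{equation}\label{boch}
\rho=2|du|^2+\mu,\qquad\Delta u=\mu-m .
\end{equation}

\begin{theorem}\label{curv}
There is a constant $C_0$, depending only on $(X,\omega)$, such that for all $(Y,E,s)$ with ${\rm rk}\,E\le2$ and every real number $\alpha\ge0$,
$$\alpha V\le C_0\|F\|_2^2+2\|m-\alpha\|_1.$$
\end{theorem}

\proof Multiply $s$ by a constant so that $0$ is a median of $u$. Then $u^+=\max(u,0)$ vanishes on half of $Y$, so $\|u^+\|_2^2\le(2/\lambda)\|du^+\|_2^2$. Testing (\ref{boch}) against $u^+$ gives
$$\int|du^+|^2+\int u^+\mu=\int u^+m\le C\|u^+\|_2\|F\|_2 .$$
Hence $\|u^+\|_2\le C\|F\|_2$, and
\begin{equation}\label{high}
\int_{\{u>1\}}(\rho+|M|)\le C\|F\|_2^2 .
\end{equation}

Fix a smooth function $\chi$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=t$ for $t\ge2$. Put $w=\chi(u)$ and $v=e^{-w}s$. Then $v$ is smooth, $|v|\le C$, and
$$\nabla^*\nabla v=Mv+e^{-w}\big(2\nabla_{{\rm grad}\,w}\,s+(\Delta w-|dw|^2)s\big).$$
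The second term vanishes where $u\le1$, and is bounded by $C(\rho+|M|)$ elsewhere. Proposition \ref{harm} and (\ref{high}) give $\|\nabla v\|_2^2\le C\|F\|_2^2$. Since $v=s$ where $u\le1$, it follows that
$$\int_{\{u>-1\}}\rho\le C\|F\|_2^2.$$

Finally test (\ref{boch}) against $\psi=\min((u+1)^+,1)$. This gives
$$\int\psi m=\int\psi\mu+\int_{\{-1<u<0\}}|du|^2\le C\|F\|_2^2 .$$
As $\psi=1$ on half of $Y$, the left side is at least $\alpha V/2-\|m-\alpha\|_1$.
\qed

\noindent{\bf Proof of Theorem \ref{C}.} Give $E=\sO_Y(D)$ a metric with harmonic curvature, and let $s$ be the canonical section. Then $m$ is a constant $\alpha$, and
$$\alpha V=2\pi\deg D,\qquad\|F\|_2^2=4\pi^2\Big(\frac{(\deg D)^2}{V}-D^2\Big).$$
Theorem \ref{curv} yields
$$D^2\le\frac{(\deg D)^2}{V}-\frac{\deg D}{2\pi C_0}.$$
So $D^2\le-\deg D/(4\pi C_0)$ whenever $\deg D\le V/(4\pi C_0)$.
\qed

Nori's theorem [No83] bounds the index of the fundamental group of an immersed curve of {\it positive} normal degree. For Kazhdan groups the threshold can be lowered, at least for the \'etale fundamental group.

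\begin{corollary}\label{nori}
Let $c$ be as in Theorem \ref{C}. Let $\Gamma\subset X$ be an irreducible curve whose normalization $\Gamma^\nu$ has genus $g$, and assume
$$2g-2-K_X\cdot\Gamma>-c\deg\Gamma .$$
Then the image of $\pi_1^{\rm et}(\Gamma^\nu)$ in $\pi_1^{\rm et}(X)$ has index at most $\deg\Gamma/c$.
\end{corollary}

\proof Take an open subgroup of index $d$ containing the image. On the corresponding cover, $\Gamma$ lifts birationally to a curve $D$ of the same degree. By adjunction, $D^2\ge2g-2-K_X\cdot\Gamma>-c\deg D$. Theorem \ref{C} gives $d<\deg\Gamma/c$. The image is closed, hence is the intersection of the open subgroups containing it.
\qed

\section{Metrics on an extension}

In this section $S\subset Y$ is a non-empty finite subscheme, and
\begin{equation}\label{ext}
0\to\sO_Y\stackrel{s}{\to}E\to\sI_S\to0
\end{equation}
is an exact sequence with $E$ locally free. Thus $\det E=\sO_Y$. A {\it metric} will be a smooth hermitian metric on $E$ of determinant $1$. We show that either $E$ has metrics to which Theorem \ref{curv} usefully applies, or $S$ lies on a divisor of small degree.

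\subsection{The energy of a metric}

The functions $u,\rho,\mu,m$ now depend on the metric $h$. Put
$$\sE(h)=\int_Y\rho .$$
This is finite. Indeed, on a log resolution of $\sI_S$ the form $\nabla s/|s|$ has at most logarithmic poles, and the pull-back of $\omega$ vanishes on the tangent lines of the exceptional curves.

On $Y\setminus S$ let $\tau$ be the section with $s\wedge\tau=1$ which is $h$-orthogonal to $s$. Write $\db\tau=\beta s$. Then $(e^{-u}s,e^u\tau)$ is a unitary frame, its connection matrix is bounded by $C\sqrt\rho$, and
\begin{equation}\label{energy}
\mu=e^{4u}|\beta|^2,\qquad\sE(h)=\int\big(2|du|^2+e^{4u}|\beta|^2\big).
\end{equation}
A change of metric changes $u$, and replaces $(\tau,\beta)$ by $(\tau+fs,\beta+\db f)$ for a function $f$.

Any other metric is of the form $he^\sigma=h(e^\sigma\cdot,\cdot)$ with $\sigma$ traceless and $h$-self-adjoint. The next lemma says that $\sE$ is Donaldson's functional, up to a constant; compare the formula for extensions in [Do85].

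\begin{lemma}\label{var}
The function $t\mapsto\sE(he^{t\sigma})$ is convex, with derivative $\int\tr(M_h\sigma)$ at $t=0$. Moreover
$$\Big|\int\tr(M_h\sigma)\Big|\le C\int\big(|\sigma|\rho+|\nabla\sigma|\sqrt\rho\big).$$
\end{lemma}

\proof The derivative of $\rho$ at $t=0$ is bounded by $C(|\sigma|\rho+|\nabla\sigma|\sqrt\rho)$. Since $S$ is finite, there are cut-off functions vanishing near $S$ and tending to $1$ in $W^{1,2}$. So it suffices to compute the derivative when $\sigma$ vanishes near $S$.

In the unitary frame above, $M_h$ has diagonal entries $\pm(\mu-\Delta u)$ and upper right entry $-e^{-2u}\db^*(e^{4u}\beta)$. The corresponding entries of $\sigma$ are $\pm2\dot u$ and $-e^{2u}\dot f$. Differentiating (\ref{energy}) now gives $\int\tr(M_h\sigma)$. The derivative of $M$ is $\partial^*\partial\sigma$, so the second derivative of $\sE$ is $\|\partial\sigma\|_2^2\ge0$.
\qed

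Fix a smooth function $\zeta:Y\to[0,1]$ which vanishes near $S$ and satisfies $\int(1-\zeta)\le V/8$. For $0<\alpha\le1$ put
$$J_\alpha(h)=\sE(h)-4\alpha\int\zeta u .$$
This functional need not be convex. We distinguish according to whether it is bounded below.

\subsection{The bounded case}

We use the solvability of the perturbed equation of Uhlenbeck and Yau: for every metric $h'$ there is a metric $h$ with
\begin{equation}\label{UY}
M_h+\log(h'^{-1}h)=0 .
\end{equation}
No stability is needed for this. See [UY86, \S\S2--3] and [LT95, Chapter 3]. (In the latter, $h'$ is chosen specially in order to start the continuity method. The same openness argument and a priori estimates apply along a path of metrics $h'$.)

Let $P_h$ be the $h$-orthogonal projection onto $\bC s$, and put $G_h=\zeta\,(2P_h-1)$. This is a smooth endomorphism of $E$.

\begin{lemma}\label{bounded}
If $J_\alpha$ is bounded below, there are metrics $h_n$ with $\|M_{h_n}-\alpha G_{h_n}\|_2\to0$, the norm being taken with respect to $h_n$.
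\end{lemma}

\proof The metrics of determinant $1$ on a fibre of $E$ form a hyperbolic $3$-space. Its geodesics are $he^{t\sigma}$, and ${\rm dist}(h,he^\sigma)=|\sigma|$. The inverse $\Log_h$ of the exponential map is $1$-Lipschitz. The map $T(h)=he^{\alpha G_h}$ adds $\alpha\zeta/2$ to $u$ and preserves $\tau$. In the upper half-space model it multiplies the height by a bounded factor, so it is $C$-Lipschitz.

Starting from any $h_1$, let $h_{n+1}=h_ne^{\sigma_n}$ solve (\ref{UY}) with $h'=T(h_n)$. By Lemma \ref{var}, $h_{n+1}$ is a critical point, hence a minimum, of the convex functional
$$h\mapsto\sE(h)+\tfrac12\int{\rm dist}(h,h')^2.$$
Compare with $h_n$, and use ${\rm dist}(h_{n+1},h')\ge|\sigma_n-\alpha G_{h_n}|$. We obtain
$$\sE(h_{n+1})-\sE(h_n)\le\alpha\int\tr(G_{h_n}\sigma_n)-\tfrac12\|\sigma_n\|_2^2 .$$
The function $\log|s|_h^2$ is convex along geodesics, so $\tr(G_{h_n}\sigma_n)\le4\zeta\,(u_{n+1}-u_n)$. Therefore
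$$J_\alpha(h_{n+1})\le J_\alpha(h_n)-\tfrac12\|\sigma_n\|_2^2,$$
and $\|\sigma_n\|_2\to0$. Finally
$$M_{h_{n+1}}=\Log_{h_{n+1}}T(h_n),\qquad\alpha G_{h_{n+1}}=\Log_{h_{n+1}}T(h_{n+1}),$$
and these differ pointwise by at most $C|\sigma_n|$.
\qed

\subsection{The unbounded case}

Here we use the regularity theorem of [UY86]; see also [Po05]. Let $\pi$ be a $W^{1,2}$ section of ${\rm End}\,E$ which is almost everywhere an $h$-orthogonal projection of rank one, and which satisfies $(1-\pi)\db\pi=0$. Then $\pi$ is the projection onto a saturated invertible subsheaf $\sL\subset E$. Its degree is given by [Si88, Lemma 3.2]:
\begin{equation}\label{CW}
\deg\sL=\frac1{2\pi}\Big(\int\tr(\pi M_h)-\int|\db\pi|^2\Big).
\end{equation}

\begin{lemma}\label{unbounded}
There are $\alpha_0,C_1>0$, depending only on $(X,\omega)$, with the following property. If $\alpha\le\alpha_0$ and $J_\alpha$ is not bounded below, then $S$ lies on an effective divisor $D$ with $\deg D\le C_1\alpha V$.
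\end{lemma}

\proof {\it (1) A reference metric.} There is a metric $h_0$ such that
$$\sE(h_0)\le\alpha V,\qquad u_0\le0,$$
and such that $e^{2u_0}$ equals a constant $\kappa$ on a set of volume at least $0.9\,V$.

To see this, start from any metric. Keep $\tau$, and replace $u$ by
$$u_0=u-\eta\cdot\big({\rm max}(u,-N)+2N\big).$$
Here the maximum is regularized, and $\eta$ is a cut-off function vanishing near $S$. Let $\eta\to1$ in $W^{1,2}$, with the support of $1-\eta$ shrinking to $S$. By (\ref{energy}) the limit of the energies is at most
$$2\int_{\{u<1-N\}}|du|^2+e^{-4N}\int\mu,$$
which tends to $0$ as $N\to\infty$. The other two properties hold for large $N$.

\medskip\noindent{\it (2) A divergent sequence.} Take metrics $h_n$ with $J_\alpha(h_n)\to-\infty$; we often omit the index $n$. Let $L$ be the mean of $u$. We have $\|u-L\|_2^2\le\sE(h)/\lambda$. It follows that $L\to+\infty$, and that for large $n$
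\begin{equation}\label{linear}
\sE(h)\le5\alpha VL .
\end{equation}
Put $\tilde u=\min(u,L)$ and $w=\tilde u^+/L$. Then $0\le w\le1$ and $w^2\le e^{4u}/L^2$. So (\ref{linear}) gives
\begin{equation}\label{w}
w\to1\ \hbox{ in }W^{1,2},\qquad\|w\beta\|_2\to0 .
\end{equation}
Thus the lines $\bC\tau$ become holomorphic. We must extract a limit different from $\bC s$, and bound its degree.

\medskip\noindent{\it (3) An estimate at every scale.} Write $\tau=\tau_0+fs$. For $b\in\bC$ and $R\ge1$ put
$$z=z_{b,R}=e^{2u_0}(f-b)/R.$$
Let $\Phi:\bC\to S^2\subset{\mathbb R}^3$ be the inverse stereographic projection. We claim that for large $n$, uniformly in $b$ and $R$,
\begin{equation}\label{scale}
\int w\,|d\Phi(z)|^2\le C\alpha V .
\end{equation}

Put $x=\log(1+|z|^2)$ and $y=\tilde u+x/4$. For fixed $n$ the function $z$ is bounded, because $h$ and $h_0$ are comparable. Since $u\to-\infty$ at $S$, the function $y^+$ vanishes near $S$. We have
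$$\db z=2z\,\db u_0+e^{2u_0}(\beta-\beta_0)/R.$$
Hence $q:=|\db z|e^{-x/2}$ satisfies $q^2\le C(\rho_0+|\beta|^2e^{-x})$. On $\{y>0\}$ we have
$$e^{-x}\le e^{4u},\qquad ye^{-x}\le L+1,\qquad ye^{-2x}\le e^{4u}.$$
So on this set
\begin{equation}\label{q}
q^2\le C(\rho_0+\mu),\qquad y\,|\db z|^2e^{-2x}\le C\big((L+1)\rho_0+\mu\big).
\end{equation}

Consider the $1$-form $\theta={\rm Im}(\bar z\,dz)/(1+|z|^2)$. With $d^c=i(\db-\partial)$,
$$|\theta-\tfrac12d^cx|\le Cq,\qquad
d\theta\wedge\omega=\big(|\partial z|^2-|\db z|^2\big)e^{-2x}\,\frac{\omega^2}2 .$$
Stokes' theorem gives
\begin{align*}
\int y^+\big(|\partial z|^2-|\db z|^2\big)e^{-2x}
&=-\int_{\{y>0\}}dy\wedge\theta\wedge\omega\\
&\le\int_{\{y>0\}}\Big(-\tfrac18|dx|^2+C|du||dx|+Cq\,(|du|+|dx|)\Big)\\
&\le C\int_{\{y>0\}}\big(|du|^2+q^2\big).
\end{align*}
Together with (\ref{q}) this yields
$$\int y^+|dz|^2e^{-2x}\le C\big(\sE(h)+(L+1)\sE(h_0)\big).$$
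Since $w\le y^+/L$, the claim follows from (\ref{linear}) and step (1).

\medskip\noindent{\it (4) Centering.} Apply the Poincar\'e inequality on $Y$ to the map $w\Phi(z)$, using (\ref{w}) and (\ref{scale}). If $\alpha_0$ is small in terms of $\lambda$, and $n$ is large, we obtain the following for every $b$ and every $R\ge1$. There is a set of volume at least $0.9\,V$ on which $\Phi(z_{b,R})$ takes its values in a ball of radius $1/100$.

Call $R$ {\it admissible} if $|f-b|\le R/\kappa$ on a set of volume at least $V/2$, for some $b$. All large $R$ are admissible. Let $R\ge1$ be admissible. Then $|z_{b,R}|\le1$ on a set of volume at least $0.4\,V$. So the ball above meets the image of the closed unit disc. Consequently $z_{b,R}$ lies in a disc of radius $1/2$ on a set of volume at least $0.9\,V$. Intersecting with $\{e^{2u_0}=\kappa\}$, we see that $R/2$ is admissible.

By descending induction $R=1$ is admissible. Choose $b=b_n$ accordingly and put $z=z_{b,1}$. Then $|z|\le1$ on a set of volume at least $0.4\,V$.

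\medskip\noindent{\it (5) The limit.} Let $\pi_n$ be the $h_0$-orthogonal projection onto the line spanned by $\tau-bs$. In the unitary frame of $h_0$ this line is spanned by $(z,1)$. Since $\db(\tau-bs)=\beta s$, we have, with respect to $h_0$,
$$|\nabla\pi_n|\le C\big(|d\Phi(z)|+\sqrt{\rho_0}\big),\qquad
|(1-\pi_n)\db\pi_n|=\frac{e^{2u_0}|\beta|}{1+|z|^2}\le|\beta| .$$
By (\ref{w}) and (\ref{scale}), a subsequence of $w_n\pi_n$ converges weakly in $W^{1,2}(Y)$ and almost everywhere. The limit $\pi$ is a projection of rank one, and
$$\|\nabla\pi\|_2^2\le C\alpha V,\qquad(1-\pi)\db\pi=0 .$$
It therefore defines an invertible subsheaf $\sL\subset E$. By step (4), $\sL\ne\sO_Y\cdot s$. So $\sL\to\sI_S$ is non-zero, and $\sL=\sO_Y(-D)$ for an effective divisor $D$ containing $S$.

By approximation, the inequality of Lemma \ref{var} holds for $\sigma=\pi-\frac12$ and $h=h_0$. As $M_{h_0}$ is traceless, this gives $|\int\tr(\pi M_{h_0})|\le C\alpha V$. Now (\ref{CW}) gives $\deg D\le C\alpha V$.
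\qed

\section{The canonical system and the covering gonality}

\noindent{\bf Proof of Theorem \ref{B}.} We may replace $S$ by a minimal subscheme for which the restriction map is not surjective. We begin as in [Re88] and [BS91].

Since $H^1(Y,K_Y)=0$, Serre duality gives ${\rm Ext}^1(\sI_S,\sO_Y)\ne0$, while ${\rm Ext}^1(\sI_{S'},\sO_Y)=0$ for every proper subscheme $S'\subset S$. Take a non-split extension (\ref{ext}). Its double dual $E^{**}$ is an extension of some $\sI_{S'}$ by $\sO_Y$, with $S'\subset S$, and $E$ is the pull-back of this extension. Hence $S'=S$, and $E$ is locally free, with $c_1(E)=0$ and $c_2(E)=\ell$. By the Chern--Weil formula every metric on $E$ satisfies
$$\|F\|_2^2=8\pi^2\ell+\|M\|_2^2 .$$

Define $\alpha$ by
$$\alpha V=17\pi^2C_0\,\ell.$$
If $\ell\le cd$ and $c$ is small, then $\alpha\le\min(1,\alpha_0,1/(8C_0))$.

Suppose that $J_\alpha$ is bounded below. For the metrics of Lemma \ref{bounded}, $m\to\alpha\zeta$ in $L^2$ and $\limsup\|M\|_2^2\le2\alpha^2V$. Theorem \ref{curv} gives
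$$\alpha V\le C_0\big(8\pi^2\ell+2\alpha^2V\big)+\frac{\alpha V}4
\le8\pi^2C_0\,\ell+\frac{\alpha V}2,$$
contrary to the choice of $\alpha$.

So $J_\alpha$ is not bounded below. By Lemma \ref{unbounded}, $S$ lies on an effective divisor of degree at most $17\pi^2C_0C_1\ell$. Let $\Gamma$ be a component which meets $S$. After decreasing $c$, Theorem \ref{C} applies to $\Gamma$ and gives $\Gamma^2<0$.
\qed

\noindent{\bf Proof of Theorem \ref{A}.} Only the first inequality needs proof. Let $c,C$ be as in Theorem \ref{B} and put $\ell=\lfloor cd\rfloor$. We may assume $\ell\ge1$.

An irreducible curve of negative self-intersection does not move. So $Y$ contains only finitely many such curves of degree at most $C\ell$. Let $Z$ be their union. By Theorem \ref{B}, every subscheme of length $\ell$ disjoint from $Z$ imposes independent conditions on $H^0(Y,K_Y)$.

By [BDELU17, Theorem 1.10], a projective manifold with this property for some proper closed subset $Z$ has covering gonality at least $\ell+1$. Hence $\cg(Y)>cd$.
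\qed

Recall that $X$ has {\it large algebraic fundamental group} if, for every positive-dimensional subvariety, the fundamental group of the normalization has infinite image in $\pi_1^{\rm et}(X)$.

\begin{corollary}
Let $X$ be a smooth projective surface such that $\pi_1(X)$ has {\rm (T)}.
\begin{enumerate}
\item The canonical map of every connected \'etale cover of sufficiently large degree is birational onto its image.
\item Suppose that $X$ has large algebraic fundamental group. Then for every $k$ there is a finite \'etale cover $X_k$ such that $K_Y$ is $k$-very ample for all connected finite \'etale covers $Y$ of $X_k$.
\end{enumerate}
\end{corollary}

\proof (1) is the case $\ell=2$ of the preceding argument.

(2) Put $N=C(k+1)$. The normalizations of the irreducible curves of degree at most $N$ in $X$ fall into finitely many topologically locally trivial families. Their fundamental groups therefore give finitely many conjugacy classes of subgroups of $\pi_1(X)$. Choose a finite quotient of $\pi_1(X)$, of order at least $(k+1)/c$, in which each of these subgroups has image of order greater than $N$. Let $X_k$ be the corresponding Galois cover. Neither $X_k$ nor any of its covers contains a curve of degree at most $N$. Now apply Theorem \ref{B} with $\ell=k+1$.
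\qed

\end{document}
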